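\documentclass[11pt]{amsart}

\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\sn}{\mathbb S^{n-1}}
\newcommand{\kne}{\mathcal K^n_e}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Div}{\operatorname{div}}

\calclayout

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title{The S-Inequality for Rotationally Invariant Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The S-inequality of Lata\l a and Oleszkiewicz says that, among symmetric convex sets of a given Gaussian measure, strips grow most slowly under dilation. We prove that the same is true for the uniform measure on the sphere, in every dimension. This settles the conjecture, recorded by Lata\l a and known for $n\leq 3$, that a band has the convex hull of least volume among symmetric subsets of $\sn$ of a given measure. It also gives the S-inequality for every rotationally invariant log-concave probability measure and, more generally, for the class of Cordero-Erausquin and Rotem. As applications, we determine the weighted $L^p$ isoperimetric function of symmetric convex bodies for $p\leq 0$, and we solve the constant-free, even, weighted $L^p$ Minkowski problem for $p\leq 0$ in the small mass regime, with the optimal bound on the mass.
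\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Throughout, $n\geq 2$, a set $K\subset\R^n$ is \textit{symmetric} if $K=-K$, and $\kne$ is the class of symmetric convex bodies. Let $\mu$ be a probability measure on $\R^n$ with continuous density $\phi$, and let $p\in\R$. The weighted $L^p$ surface area measure of $K\in\kne$ is
\[
S^\mu_{K,p}(\omega)=\int_{n_K^{-1}(\omega)}\langle y,n_K(y)\rangle^{1-p}\phi(y)\,d\mathcal H^{n-1}(y),\qquad \omega\subset\sn \text{ Borel},
\]
where $n_K$ is the Gauss map. We write $S^\mu_p(K)$ for its total mass. The \textit{weighted $L^p$ Minkowski problem} asks which measures $\nu$ on $\sn$ are of this form. It goes back to Livshyts \cite{Liv19} and, for the Gaussian measure, to Huang, Xi and Zhao \cite{HXZ21}; see also \cite{KL23,FHX23}.

Langharst, Liu and Tang \cite{LLT} developed this problem for rotationally invariant $\mu$. They solved it up to a multiplicative constant for all $p$. For $p>0$, they removed the constant when the mass of $\nu$ is small. What ``small'' means is governed by an \textit{$L^p$ isoperimetric function}, that is, a lower bound for $S^\mu_p(K)$ in terms of $\mu(K)$. Their results take such a bound as an input, and their appendix raises the problem of finding sharp ones over $\kne$. The case $p=0$ has a simple meaning, because
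\begin{equation}\label{eq:S0}
S_0^\mu(K)=\frac{d}{dt}\mu(tK)\Big|_{t=1}.
\end{equation}
We are therefore led to ask: which symmetric convex set of a given measure grows most slowly under dilation?

For the Gaussian measure $\gamma_n$, the answer is a strip
\[
P_b=\{x\in\R^n:|x_n|\leq b\},\qquad b>0 .
\]
That is, $\gamma_n(K)=\gamma_n(P_b)$ implies $\gamma_n(tK)\geq\gamma_n(tP_b)$ for $t\geq 1$. This is the \textit{S-inequality}. It was conjectured by Shepp, and proved by Sudakov and Zalgaller \cite{SZ74} for $n\leq 3$, by Kwapie\'n and Sawa \cite{KS93} for unconditional sets, and by Lata\l a and Oleszkiewicz \cite{LO99} in general.

Two other Gaussian inequalities for symmetric convex sets, the (B)-theorem \cite{CFM04} and the Gardner--Zvavitch inequality \cite{EM21}, were extended to rotationally invariant measures by Cordero-Erausquin and Rotem \cite{CER23}. The recent proof of the logarithmic Brunn--Minkowski inequality \cite{OAI26} gives the (B)-theorem for all even log-concave measures. Much less is known about the S-inequality. It holds for ideals under certain product measures \cite{NT14}. There are also dilation inequalities for all $s$-concave measures \cite{BN08}, which are sharp over that class rather than for a given measure.

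In his ICM address, Lata\l a \cite{Lat02} asked for the extension of the S-inequality to rotationally invariant measures. He also singled out a geometric conjecture behind it: \textit{among symmetric subsets of $\sn$ of a given measure, a band has the convex hull of least volume.} This is known for $n\leq 3$ from \cite{SZ74} and, to our knowledge, has been open for every $n\geq 4$.

\subsection{Dilations of Symmetric Convex Sets}
Let $\sigma$ be the uniform probability measure on $\sn$. For $K\subset\R^n$, we write $\sigma(K)$ for $\sigma(K\cap\sn)$. Our main result is the S-inequality for $\sigma$.

\begin{theorem}\label{t:sphere}
Let $K\subset\R^n$ be a closed, symmetric, convex set, and let $b\in(0,1)$ be such that $\sigma(K)=\sigma(P_b)$. Then
\[
\sigma(tK)\geq\sigma(tP_b)\quad\text{for } t\geq 1,\qquad \sigma(tK)\leq\sigma(tP_b)\quad\text{for } 0<t\leq 1 .
\]
If equality holds for some $t\neq 1$ with $tb<1$, then $K\cap\sn$ is a rotation of $P_b\cap\sn$.
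\end{theorem}

The convex hull conjecture follows. We denote the Euclidean unit ball by $B_2^n$ and its volume by $\kappa_n$.

\begin{corollary}\label{c:hull}
Let $A\subset\sn$ be a symmetric Borel set with $\sigma(A)=\sigma(P_b)$, where $b\in(0,1)$. Then
\[
\vol_n(\conv A)\geq \vol_n(P_b\cap B_2^n),
\]
with equality if and only if $A$ is a rotation of $P_b\cap\sn$, up to a null set.
\end{corollary}

We next turn to measures on $\R^n$. As in \cite{LLT}, let $\mathcal M_n$ be the class of probability measures with density $\psi(|x|)$, where $\psi=e^{-V}$, the function $V:(0,\infty)\to(-\infty,\infty]$ is nondecreasing, and $s\mapsto V(e^s)$ is convex. This is the class introduced in \cite{CER23}. It contains all rotationally invariant log-concave probability measures, such as the uniform measure on a ball. It also contains heavy-tailed measures such as the Cauchy distributions.

\begin{theorem}\label{t:S}
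Let $\mu\in\mathcal M_n$, let $K\subset\R^n$ be a closed, symmetric, convex set, and let $b>0$ be such that $\mu(K)=\mu(P_b)<1$. Then
\[
\mu(tK)\geq\mu(tP_b)\quad\text{for } t\geq 1,\qquad \mu(tK)\leq\mu(tP_b)\quad\text{for } 0<t\leq 1 .
\]
If $s\mapsto V(e^s)$ is finite and strictly convex, then equality for some $t\neq 1$ forces $K$ to be a rotation of $P_b$.
\end{theorem}

Some condition beyond monotonicity of the density is needed: Example~\ref{ex:fail} shows that the conclusion fails, in every dimension, for a suitable nonincreasing $\psi$. Our proof does not use the Gaussian S-inequality, and so it also gives a new proof of that theorem.

\subsection{Existence Results in the small mass regime}
Let $\mathcal M_n^+$ consist of those $\mu\in\mathcal M_n$ whose density is bounded and everywhere positive. For such $\mu$, we may regard $\psi$ as a continuous function on $[0,\infty)$. Set
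\[
\Phi_\mu(b)=\mu(P_b),\qquad\text{so that}\qquad \Phi_\mu'(b)=2\int_{\R^{n-1}}\psi\big(\sqrt{b^2+|y|^2}\big)\,dy .
\]
Following \cite{LLT}, we say that $\mu$ has Property \textbf{(D)}$_p$ if $r^{n-p}\psi(r)\to0$ as $r\to\infty$. For $p=0$ this is automatic, and for log-concave $\mu$ it holds for every $p$.

\begin{theorem}\label{t:iso}
Let $p\leq 0$ and $\mu\in\mathcal M_n^+$. If $K\in\kne$ and $\mu(K)=\Phi_\mu(b)$, then
\[
S_p^\mu(K)\geq b^{1-p}\,\Phi_\mu'(b).
\]
If $\mu$ has Property \textbf{(D)}$_p$, then the right-hand side is the infimum of $S^\mu_p(K)$ over all such $K$.
\end{theorem}

The restriction on $p$ is necessary. For $p>0$ and $b\to0$, the right-hand side has order $b^{1-p}$, while the ball of the same measure gives the smaller order $b^{1-p/n}$. We make no claim about the minimizers for $p>0$. The case $p=1$ is the convex version of the symmetric isoperimetric problem; see \cite{BJ20,Hei22,Mil26} for the Gaussian measure.

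The small mass theorems of \cite{LLT} concern $p>0$. We can now treat all $p\leq0$, and with the best possible bound on the mass. Put
\[
\mathfrak m_p(\mu)=\sup_{b>0}\, b^{1-p}\,\Phi'_\mu(b).
\]

\begin{theorem}\label{t:mink}
Let $p\leq0$, and let $\mu\in\mathcal M_n^+$ have Property \textbf{(D)}$_p$.
\begin{enumerate}
\item Let $\nu$ be an even Borel measure on $\sn$, not concentrated on any great subsphere, with $\nu(\sn)<\mathfrak m_p(\mu)$. Then there exists $K\in\kne$ such that $S^\mu_{K,p}=\nu$. Given any $b$ with $\nu(\sn)<b^{1-p}\Phi'_\mu(b)$, one can take $\mu(K)>\Phi_\mu(b)$.
\item The constant $\mathfrak m_p(\mu)$ is finite. For every $M>\mathfrak m_p(\mu)$, there is an even measure $\nu$ of mass $M$, with smooth positive density, such that $\nu\neq S^\mu_{K,p}$ for all $K\in\kne$.
\end{enumerate}
\end{theorem}

In particular, no subspace concentration condition is needed when $p=0$.

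\subsection{Isoperimetry in a Band}
For $0\leq\alpha\leq\pi/2$, let $Z_\alpha=\{x\in\sn:|x_n|\leq\sin\alpha\}$. All of the results above are derived from the following inequality, which involves neither convexity nor symmetry. Here $\Per(E)$ is the full perimeter of $E$ in $\sn$, including any part that lies on $\partial Z_\alpha$.

\begin{theorem}\label{t:band}
Let $0<\theta\leq\alpha<\pi/2$, and let $E\subset Z_\alpha$ be a Borel set with $\sigma(E)=\sigma(Z_\theta)$. Then
\[
\tan\alpha\,\Per(E)\geq\tan\theta\,\Per(Z_\theta),
\]
and the inequality is strict if $\theta<\alpha$.
\end{theorem}

The idea of reducing an S-inequality to a bound on the product of inradius and perimeter is due to Lata\l a and Oleszkiewicz \cite{LO99}, and Theorem~\ref{t:band} is the spherical counterpart of their bound. They prove theirs by Ehrhard symmetrization and an analysis in the plane. We argue differently. We minimize the deficit over the set $E$ and the width $\alpha$ \textit{simultaneously}. Varying $E$ determines the mean curvature of the part of $\partial E$ inside the band. Varying $\alpha$ bounds the area of the part that lies on $\partial Z_\alpha$. Since no point of $E$ is farther than $\alpha$ from $\partial E$, these two facts give an upper bound for $\sigma(E)$, by the Heintze--Karcher estimate \cite{HK78} used as in Gromov's proof of L\'evy's inequality \cite{Gro99}. When $\alpha$ is close to $\theta$, this bound is smaller than $\sigma(Z_\theta)$, which is a contradiction. When $\alpha$ is far from $\theta$, the ordinary isoperimetric inequality is enough. The two ranges overlap in every dimension.

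Section~\ref{sec:prelim} fixes notation and recalls the regularity theory that we use. Sections~\ref{sec:wide} and~\ref{sec:narrow} contain the two elementary inequalities that cover the two ranges. We prove Theorem~\ref{t:band} in Section~\ref{sec:band}, and Theorems~\ref{t:sphere} and~\ref{t:S} and Corollary~\ref{c:hull} in Section~\ref{sec:dil}. Theorems~\ref{t:iso} and~\ref{t:mink} are proved in Section~\ref{sec:small}.

\section{Preliminaries}\label{sec:prelim}
We use the abbreviations
\[
m=n-2,\qquad k=n-3,\qquad \delta=\frac{3}{2n}.
\]
Let $\mathcal A=\mathcal H^{m}/\mathcal H^{n-1}(\sn)$. If $E\subset\sn$ has finite perimeter, then $\Per(E)$ is the $\mathcal A$-measure of its reduced boundary. Otherwise, $\Per(E)=\infty$. We refer to \cite{Mag12} for the standard facts on such sets.

Let $\ell(x)=\arcsin x_n$ be the latitude, and let $c=\mathcal A(\{\ell=0\})$. Then
\[
F(\theta):=\sigma(Z_\theta)=2c\int_0^\theta\cos^m s\,ds,\qquad \Per(Z_\theta)=F'(\theta)=2c\cos^m\theta .
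\]
Define a smooth function $J$ on $(0,1)$ by $J(F(\theta))=F'(\theta)\tan\theta$. Differentiation gives
\begin{equation}\label{eq:Jprime}
J'(F(\theta))=1-k\tan^2\theta .
\end{equation}
For $n\geq4$, the function $J$ extends continuously to $[0,1]$, with $J(0)=J(1)=0$.

Let $I(v)$ be the perimeter of a spherical cap of measure $v$. The isoperimetric inequality on the sphere says that $\Per(E)\geq I(\sigma(E))$. For $n\geq3$, the function $I$ is strictly increasing on $[0,1/2]$, and $I(v)=I(1-v)$.

Given $0\leq\theta<\alpha<\pi/2$, we will always write
\begin{equation}\label{eq:params}
\begin{gathered}
T=\tan\alpha,\qquad X=\tan^2\alpha,\qquad Y=\tan^2\theta,\qquad \zeta=\frac{X-Y}{1+X}\in(0,1),\\
\lambda=\frac{1-kY}{T},\qquad \beta=\frac1{1+k\zeta}.
\end{gathered}
\end{equation}
Since $1-kY+mX=(1+X)(1+k\zeta)$, we have
\begin{equation}\label{eq:gap}
\lambda+mT=\frac{1+X}{\beta T}.
\end{equation}
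We call the band $Z_\alpha$ \textit{wide} (relative to $\theta$) if $\zeta\geq\delta$, and \textit{narrow} if $\zeta\leq\delta$.

We will need the regularity theory for almost minimizers of perimeter; see \cite{Tam84} and \cite[Chapters 21, 26 and 28]{Mag12}. It applies on the sphere because, in a stereographic chart, a set as in the next statement is an almost minimizer of Euclidean perimeter.

\begin{proposition}\label{p:reg}
Let $E\subset\sn$ have finite perimeter and $0<\sigma(E)<1$. Suppose that there is $\Lambda$ such that $\Per(E)\leq\Per(E')+\Lambda\,\sigma(E\triangle E')$ for every Borel set $E'\subset\sn$. Then, after a modification on a null set, $E$ is open, $\partial E$ is the support of its perimeter measure, and there is a relatively open set $\Sigma\subset\partial E$ with the following properties.
\begin{enumerate}
\item $\Sigma$ is a hypersurface of class $C^{1,\epsilon}$ for some $\epsilon>0$, with $E$ locally on one side of it. Moreover, $\mathcal A(\partial E\setminus\Sigma)=0$ and $\Per(E)=\mathcal A(\Sigma)$.
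\item If an open geodesic ball is disjoint from $\partial E$, then every point of $\partial E$ on its boundary belongs to $\Sigma$.
\end{enumerate}
\end{proposition}

Item (2) is Gromov's observation \cite{Gro99}. At such a point, a blow-up of $E$ or of its complement is a minimizing cone contained in a half-space. It is therefore a half-space \cite[Chapter 15]{Giu84}, and the point is regular.

Finally, we recall the variational formula of \cite{KL23}; see also \cite[Section 2]{LLT}. Let $h_K$ be the support function of $K$, and let $[f]=\{x:\langle x,u\rangle\leq f(u)\text{ for all }u\in\sn\}$ be the Wulff shape of a positive function $f$. If $\mu$ has continuous density, $K\in\kne$ and $g\in C(\sn)$, then
\begin{equation}\label{eq:var}
\frac{d}{ds}\mu([h_K+sg])\Big|_{s=0}=\int_{\sn}g\,dS^\mu_{K,1}.
\end{equation}

\section{The case of wide bands}\label{sec:wide}
In this section, we show that the isoperimetric inequality implies Theorem~\ref{t:band} when the band is wide.

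\begin{lemma}\label{l:wide}
Let $n\geq4$ and $0<\theta<\alpha<\pi/2$. If $\zeta\geq\delta$, then $T\,I(F(\theta))>J(F(\theta))$.
\end{lemma}

\begin{proof}
Define $\hat J$ on $(0,1)$ by
\[
\hat J(F(\theta))=G(\theta)F'(\theta),\qquad G(\theta)^2=\frac{(1-\delta)Y}{Y+\delta}.
\]
The hypothesis reads $X\geq(Y+\delta)/(1-\delta)$, and so $J(F(\theta))/T\leq\hat J(F(\theta))$. It therefore suffices to prove that $\hat J<I$ on $(0,1)$. We claim that
\begin{equation}\label{eq:sub}
\Big(\frac{\hat J}{c}\Big)^2\Big(1+\frac{(\hat J')^2}{m^2}\Big)^m<1\qquad\text{on }(0,1).
\end{equation}

Assume this for the moment. Then $\hat J<c$, so $\hat J(v)=c\cos^m\theta_1$ for some $\theta_1=\theta_1(v)\in(0,\pi/2)$. Let $u(v)<1/2$ be the measure of the cap $\{\ell>\theta_1\}$. Then $I(u)=\hat J$ and $u'=\hat J'/(m\tan\theta_1)$, so \eqref{eq:sub} says that $|u'|<1$. Since $\hat J$ tends to zero at both ends of $(0,1)$, so does $u$. Hence $u(v)<\min\{v,1-v\}$, and $\hat J(v)=I(u(v))<I(v)$.

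To prove \eqref{eq:sub}, put $r=\delta/(Y+\delta)\in(0,1)$ and $\eta=r(1+Y)=\delta+(1-\delta)r$. Then
\[
Y=\frac{\delta(1-r)}{r},\qquad G^2=(1-\delta)(1-r),\qquad \frac{G'}{G}=\frac{\eta}{\tan\theta},\qquad \hat J'(F(\theta))=\frac{G}{\tan\theta}(\eta-mY).
\]
Expanding the square, and using $r+\delta(1-\delta)(1-r)^2=\eta\,(1-\delta+\delta r)$, we get
\begin{align*}
\cos^2\theta\,\Big(1+\frac{(\hat J')^2}{m^2}\Big)
&=\frac r\eta\Big(1+\frac{(1-\delta)r}{\delta}\Big(Y-\frac\eta m\Big)^2\Big)\\
&=1-\delta+\delta r-\frac{2(1-\delta)r(1-r)}{m}+\frac{(1-\delta)r^2\eta}{\delta m^2}
=(1-\delta)\Big(1+\frac{\Pi(r)}m\Big).
\end{align*}
Here, since $m\delta/(1-\delta)=3m/(2m+1)$,
\[
\Pi(r)=\Big(\frac{3m}{2m+1}-2\Big)r+\Big(2+\frac1m\Big)r^2+\frac{2m+1}{3m}\,r^3 .
\]
As $\hat J/c=2G\cos^m\theta$, the left-hand side of \eqref{eq:sub} is at most
\[
4(1-\delta)^{n-1}\cdot(1-r)e^{\Pi(r)} .
\]
We show that both factors are smaller than one.

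For $n=4$, we have $(1-\delta)^{n-1}=125/512<1/4$. For $n\geq5$,
\[
-(n-1)\log(1-\delta)\geq(n-1)\frac{2\delta}{2-\delta}=\frac{6(n-1)}{4n-3}\geq\frac{24}{17}>\log4 .
\]
For the second factor, we use $m\geq2$. It gives $\frac{3m}{2m+1}\leq\frac32-\frac3{5m}$ and $\frac1m(r-\frac35)\leq\frac r5$, whence
\[
\frac{\Pi(r)}{r}\leq \Pi_0(r):=-\frac12+\frac{11}5r+\frac56r^2 .
\]
The function $-r^{-1}\log(1-r)$ is convex on $(0,1)$. It therefore lies above its tangent line at $r=3/4$, which is
\[
r\longmapsto\frac83\log2+\Big(\frac{16}3-\frac{32}9\log2\Big)\Big(r-\frac34\Big).
\]
At $r=0$, this line exceeds $-0.31>\Pi_0(0)$. At $r=1$, it exceeds $2.56>38/15=\Pi_0(1)$. Since $\Pi_0$ is convex, the line lies above $\Pi_0$ on all of $[0,1]$. Thus $\Pi(r)<-\log(1-r)$, as required.
\end{proof}

\section{The case of narrow bands}\label{sec:narrow}
The following quantity will appear as an upper bound for $\sigma(E)/\Per(E)$. With the notation \eqref{eq:params}, set
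\begin{equation}\label{eq:HK}
\mathcal V(\alpha,\theta)=\int_0^\alpha\Big[\beta(\cos s+T\sin s)^m+(1-\beta)\Big(\cos s-\frac\lambda m\sin s\Big)_+^m\Big]ds .
\end{equation}

\begin{lemma}\label{l:narrow}
Let $n\geq4$ and $0<\theta<\alpha<\pi/2$. If $\zeta\leq\delta$, then
\[
\mathcal V(\alpha,\theta)<\frac{T\,F(\theta)}{J(F(\theta))}.
\]
\end{lemma}

We will write both sides as integrals against a common weight. A sign change argument then reduces the lemma to the limiting case $\theta=0$, with which we begin.

\begin{lemma}\label{l:zero}
Let $n\geq4$ and $0<\sin^2\alpha\leq\delta$. Then $\mathcal V(\alpha,0)<\tan\alpha$.
\end{lemma}

\begin{proof}
Here $\zeta=\sin^2\alpha$ and $\lambda=1/T$. Substituting $\tan s=Tq$ in the second term of \eqref{eq:HK}, we find that $\mathcal V(\alpha,0)/T=\beta\,\Gamma+(1-\beta)\,\Xi$, where
\[
\Gamma=\frac{1}{T\cos^m\alpha}\int_0^\alpha\cos^m s\,ds,\qquad \Xi=\int_0^1\Big(1-\frac qm\Big)^m(1+Xq^2)^{-n/2}dq .
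\]
So we must show that
\begin{equation}\label{eq:goal}
\frac{\Gamma-1}{k\zeta}+\Xi<1 .
\end{equation}
Put $x=n\zeta\in(0,3/2]$ and $\epsilon=1/n\in(0,1/4]$.

Let $a_0=1$ and $a_{j+1}=a_j(n+2j)/(2j+3)$. Termwise differentiation shows that
\[
\int_0^\alpha\cos^m s\,ds=\sin\alpha\,\cos^{m+1}\alpha\sum_{j\geq0}a_j\sin^{2j}\alpha .
\]
Thus $\Gamma=(1-\zeta)\sum_j a_j\zeta^j$. Since $a_{j+1}-a_j=ka_j/(2j+3)$, we obtain
\[
\frac{\Gamma-1}{k\zeta}=\sum_{j\geq0}\frac{a_j\zeta^j}{2j+3}=\sum_{j\geq0}\frac{x^j\prod_{i=0}^{j-1}(1+2i\epsilon)}{3\cdot5\cdots(2j+3)}=:U(x,\epsilon).
\]

Next, for $q\in[0,1]$ we have $(1-q/m)^m\leq e^{-q-\epsilon q^2/2}$. By concavity of the logarithm,
\[
n\log(1+Xq^2)\geq nq^2\log(1+X)=-nq^2\log(1-\zeta)\geq q^2\Big(x+\frac{\epsilon x^2}2\Big).
\]
Since $x^2/2\geq x-1/2$, it follows that
\[
\Xi\leq N\Big(x+\epsilon\Big(x+\frac12\Big)\Big),\qquad\text{where}\quad N(y)=\int_0^1e^{-q-yq^2/2}\,dq .
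\]

The function $U(x,\epsilon)+N(x+\epsilon(x+\frac12))$ is convex in each variable separately on $[0,3/2]\times[0,1/4]$. So it suffices to check that it is less than one at the corners. For $x=0$, it is at most $\frac13+1-e^{-1}<1$. For $x=3/2$, we bound the tail of the series by a geometric series, of ratio $1/6$ when $\epsilon=0$ and of ratio $3/8$ when $\epsilon=1/4$:
\[
U\big(\tfrac32,0\big)\leq\frac13+\frac1{10}+\frac3{140}\cdot\frac65<0.460,\qquad
U\big(\tfrac32,\tfrac14\big)\leq\frac13+\frac1{10}+\frac9{280}+\frac3{280}\cdot\frac85<0.483 .
\]
From $e^{-s}\leq1-s+s^2/2$ for $s\geq0$, we get
\[
N(y)\leq\Big(1-\frac1e\Big)-\frac y2\Big(2-\frac5e\Big)+\frac{y^2}8\Big(24-\frac{65}e\Big),
\]
so that $N(3/2)<0.537$ and $N(2)<0.516$. The values at the two remaining corners are therefore less than $0.997$ and $0.999$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:narrow}]
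Put $z=k\zeta$ and $a=m\beta-1=k(1-\zeta)/(1+z)>0$. For $\omega\in[0,1]$, define
\[
D(\omega)=1-\zeta+\zeta\omega^2,\qquad f(\omega)=D(\omega)^{k/2},\qquad g(\omega)=\beta+(1-\beta)\Big(\frac{a+\omega}{a+1}\Big)^m .
\]
These functions depend only on $n$ and $\zeta$. Let $W_X(\omega)=(1+X\omega^2)^{-n/2}$.

\smallskip
\textit{Step 1: a common weight.} We substitute $\tan(\alpha-s)=T\omega$. Then
\[
A:=\cos s+T\sin s=\Big(\frac{1+X}{1+X\omega^2}\Big)^{1/2},\qquad \sin s=\frac{AT(1-\omega)}{1+X},\qquad |ds|=\frac{T\,d\omega}{1+X\omega^2}.
\]
By \eqref{eq:gap}, $\cos s-\frac\lambda m\sin s=A\,\frac{a+\omega}{a+1}$. Therefore
\begin{equation}\label{eq:g}
\mathcal V(\alpha,\theta)=\int_0^\alpha A^mg\,ds=T(1+X)^{m/2}\int_0^1g\,W_X\,d\omega ,
\end{equation}
and this formula is also valid for $\theta=0$. In the integral $\int_0^\theta\cos^m y\,dy$, we substitute $\sin y=\frac{\sin\theta}{\sin\alpha}\sin(\alpha-s)$. Since $X(1-\sin^2\theta/\sin^2\alpha)=\zeta/(1-\zeta)$ and $1+Y=(1+X)(1-\zeta)$, we have
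\[
\cos^2y=A^2D\cos^2\theta,\qquad \cos y\,|dy|=\frac{A\sin\theta}{T}\,|ds| .
\]
Hence
\begin{equation}\label{eq:f}
\frac{T\,F(\theta)}{J(F(\theta))}=\int_0^\alpha A^mf\,ds=T(1+X)^{m/2}\int_0^1f\,W_X\,d\omega .
\end{equation}
So we must prove that $\int_0^1(f-g)W_X\,d\omega>0$.

\smallskip
\textit{Step 2: one sign change.} We claim that there is $\omega_0\in[0,1]$ such that $f\geq g$ on $(0,\omega_0)$ and $f\leq g$ on $(\omega_0,1)$. We have $f(1)=g(1)=1$, and
\[
f'(\omega)=z\,\omega D^{k/2-1},\qquad g'(\omega)=z\Big(\frac{a+\omega}{a+1}\Big)^k .
\]
Let $\chi=\log(f'/g')$. Then $\chi(0^+)=-\infty$ and $\chi(1)=0$. Also, $\chi'=Q/(\omega D\,(a+\omega))$, where
\[
Q(\omega)=a(1-\zeta)-(k-1)(1-\zeta)\,\omega+a(k-1)\zeta\,\omega^2-\zeta\omega^3 .
\]
Note that $Q(0)>0$. We check that $Q$ changes sign at most once in $(0,1)$.

If $z\leq1$, then $2a\zeta=2z(1-\zeta)/(1+z)\leq1-\zeta$, and so
\[
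Q'(\omega)=-(k-1)(1-\zeta-2a\zeta\omega)-3\zeta\omega^2<0\qquad\text{on }(0,1).
\]
If $z>1$, then the bound $z\leq 3k/(2k+6)$ forces $k\geq7$ and $a=(k-z)/(1+z)>1$. Thus $Q''=2\zeta(a(k-1)-3\omega)>0$ on $(0,1)$. Moreover, $Q(1)=(1-(k+2)\zeta)/(1+z)<0$. In both cases, $Q$ changes sign at most once.

Consequently, $\chi$ increases from $-\infty$ and then, possibly, decreases to $0$. So $\chi$ is first negative and then, possibly, positive. It follows that $f-g$ first decreases and then, possibly, increases to the value $0$ at $\omega=1$. This proves the claim.

\smallskip
\textit{Step 3: reduction to $\theta=0$.} Choose $\alpha_0$ with $\sin^2\alpha_0=\zeta$, and let $X_0=\tan^2\alpha_0=\zeta/(1-\zeta)$. The pair $(\alpha_0,0)$ has the same parameter $\zeta$ as $(\alpha,\theta)$. Since $\int_0^1D^{-3/2}d\omega=1/(1-\zeta)$, formula \eqref{eq:g} and Lemma~\ref{l:zero} give
\[
(1+X_0)^{m/2}\int_0^1f\,W_{X_0}\,d\omega=1>\frac{\mathcal V(\alpha_0,0)}{\tan\alpha_0}=(1+X_0)^{m/2}\int_0^1g\,W_{X_0}\,d\omega .
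\]
Finally, $X\geq X_0$, so the ratio $W_X/W_{X_0}$ is nonincreasing in $\omega$. By Step 2,
\[
\int_0^1(f-g)W_X\,d\omega\geq\frac{W_X(\omega_0)}{W_{X_0}(\omega_0)}\int_0^1(f-g)W_{X_0}\,d\omega>0 .\qedhere
\]
\end{proof}

\section{The Isoperimetric Inequality in a Band}\label{sec:band}

\begin{proof}[Proof of Theorem~\ref{t:band}]
If $\theta=\alpha$, then $E=Z_\alpha$ up to a null set, and equality holds. So let $\theta<\alpha$. We may assume that $E$ has finite perimeter.

For $n=2$, the set $E$ is a finite union of arcs. If there are at least two, then $\Per(E)\geq\Per(Z_\theta)$, and we are done. If there is only one, then $2\theta\leq\alpha$, and we use $\tan\alpha>2\tan\theta$ and $2\Per(E)=\Per(Z_\theta)$.

For $n=3$, we have $J(v)=v$. The vector field $\tan\ell\,\nabla\ell$ has divergence $1$, and its length is at most $\tan\alpha$ on $Z_\alpha$. The divergence theorem gives $\sigma(E)\leq\tan\alpha\,\Per(E)$. Equality would force the reduced boundary of $E$ to lie in $\partial Z_\alpha$ up to an $\mathcal A$-null set. Then $\sigma(E)\in\{0,F(\alpha)\}$, which is excluded.

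From now on, $n\geq4$. For $\alpha\in(0,\pi/2)$ and Borel $E\subset Z_\alpha$, define the deficit
\[
\mathcal D(\alpha,E)=\tan\alpha\,\Per(E)-J(\sigma(E)).
\]
Suppose, for a contradiction, that $\mathcal D(\alpha,E)\leq0$ for some pair with $0<\sigma(E)<F(\alpha)$. We proceed in five steps.

\smallskip
\textit{Step 1: a minimizing pair.} We claim that $\mathcal D$ attains its infimum over all pairs at a pair with $0<\sigma(E)<F(\alpha)$. If the infimum is zero, the given pair will do. Suppose that it is negative, and take a minimizing sequence $(\alpha_j,E_j)$ with negative deficits. Since $J(0)=J(1)=0$, the numbers $\sigma(E_j)$ stay in a compact subset of $(0,1)$. As $F(\alpha_j)\geq\sigma(E_j)$, the $\alpha_j$ stay away from $0$. From
\[
\tan\alpha_j\,I(\sigma(E_j))\leq\tan\alpha_j\,\Per(E_j)\leq\max J,
\]
they stay away from $\pi/2$, and the perimeters are bounded. Compactness and lower semicontinuity of perimeter give a minimizer. Its deficit is negative, so it is neither a null set nor the whole band.

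Fix such a minimizer $(\alpha,E)$. Write $v=\sigma(E)=F(\theta)$ and $\mathsf P=\Per(E)$, and use the notation \eqref{eq:params}. We have $0<\theta<\alpha$ and
\begin{equation}\label{eq:neg}
T\,\mathsf P\leq J(v).
\end{equation}
Since $\mathsf P\geq I(v)$, Lemma~\ref{l:wide} shows that $\zeta<\delta$.

\smallskip
\textit{Step 2: regularity.} Let $\xi$ be a smooth vector field on $\sn$ with $|\xi|\leq1$ that equals the outer normal of $Z_\alpha$ on $\partial Z_\alpha$. Let $E'\subset\sn$ have finite perimeter. The divergence theorem gives
\[
\Per(E'\cup Z_\alpha)\geq\int_{E'\cup Z_\alpha}\Div\xi\,d\sigma=\Per(Z_\alpha)+\int_{E'\setminus Z_\alpha}\Div\xi\,d\sigma .
\]
Combined with $\Per(E'\cap Z_\alpha)+\Per(E'\cup Z_\alpha)\leq\Per(E')+\Per(Z_\alpha)$, this yields
\[
\Per(E'\cap Z_\alpha)\leq\Per(E')+\|\Div\xi\|_\infty\,\sigma(E'\setminus Z_\alpha).
\]
Also, $|J(v')-J(v)|\leq C|v'-v|$ for all $v'\in[0,1]$, because $J$ is bounded and is differentiable at $v$. Comparing $(\alpha,E)$ with $(\alpha,E'\cap Z_\alpha)$, we see that Proposition~\ref{p:reg} applies to $E$. We pass to the open representative given there, whose closure lies in $Z_\alpha$.

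Let $\Sigma_0=\partial E\cap\partial Z_\alpha$. Each point of $\Sigma_0$ is touched by one of the two caps that make up $\sn\setminus Z_\alpha$. Hence $\Sigma_0\subset\Sigma$, and on $\Sigma_0$ the outer unit normal $\mathbf n$ of $E$ is that of $Z_\alpha$. Let $\Sigma_1=\Sigma\setminus\Sigma_0$. Flows supported in the interior of the band keep $E$ inside the band. The first variation of $\mathcal D(\alpha,\cdot)$ therefore shows that $\Sigma_1$ has constant mean curvature in the weak sense, and so it is smooth. By \eqref{eq:Jprime}, the sum of its principal curvatures with respect to $\mathbf n$ is
\[
\kappa_1+\dots+\kappa_m=\frac{J'(v)}{T}=\lambda .
\]
Let $\beta_0=\mathcal A(\Sigma_0)/\mathsf P\in[0,1]$, so that $\mathcal A(\Sigma_1)=(1-\beta_0)\mathsf P$.

\smallskip
\textit{Step 3: the volume of tubes.} Let $y\in\sn\setminus\partial E$, and let $x\in\partial E$ be a nearest point, at distance $r$. By Proposition~\ref{p:reg}(2), $x\in\Sigma$. Thus $y=x\cos r\pm\mathbf n(x)\sin r$, with the plus sign if $y\notin E$ and the minus sign if $y\in E$.

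For $x\in\Sigma_1$, the Jacobian of the map $(x,r)\mapsto y$ is $\prod_i(\cos r\pm\kappa_i\sin r)$. All of its factors are nonnegative, because $x$ is a nearest point. By the inequality of arithmetic and geometric means, it is at most $(\cos r\pm\frac\lambda m\sin r)_+^m$. For $x\in\Sigma_0$, the map is a restriction of the normal exponential map of $\partial Z_\alpha$, whose Jacobian is $(\cos r\mp T\sin r)^m$.

Let $E_s=\{\dist(\cdot,E)<s\}$. As $s\to0^+$, the area formula gives
\begin{equation}\label{eq:out}
\begin{split}
\sigma(E_s)&\leq v+\mathsf P\int_0^s\Big[\beta_0(\cos r-T\sin r)^m+(1-\beta_0)\Big(\cos r+\frac\lambda m\sin r\Big)^m\Big]dr\\
&=v+\mathsf Ps+\frac{\mathsf P}{2}\big(\lambda-\beta_0(\lambda+mT)\big)s^2+O(s^3).
\end{split}
\end{equation}
Every point of $E$ is within distance $\alpha$ of $\partial E$, since it is joined to $\partial Z_\alpha$ by a meridian arc of length at most $\alpha$. So the area formula also gives
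\begin{equation}\label{eq:in}
v\leq\mathsf P\int_0^\alpha\Big[\beta_0(\cos r+T\sin r)^m+(1-\beta_0)\Big(\cos r-\frac\lambda m\sin r\Big)_+^m\Big]dr .
\end{equation}

\smallskip
\textit{Step 4: the contact area.} We show that $\beta_0\leq\beta$. For small $r>0$, we have $E_r\subset Z_{\alpha+r}$. Minimality of $(\alpha,E)$ then implies
\begin{equation}\label{eq:min}
\tan(\alpha+r)\Per(E_r)\geq T\,\mathsf P+J(\sigma(E_r))-J(v).
\end{equation}
By \eqref{eq:out}, $\sigma(E_r)=v+O(r)$, and so $\Per(E_r)\geq\mathsf P-O(r)$. The coarea formula gives
\begin{equation}\label{eq:coarea}
\sigma(E_s)=v+\int_0^s\Per(E_r)\,dr .
\end{equation}
Together with \eqref{eq:out}, this shows that $\sigma(E_r)=v+\mathsf Pr+O(r^2)$. We insert this expansion into \eqref{eq:min}, and use $J'(v)=T\lambda$ and $\tan(\alpha+r)=T+(1+X)r+O(r^2)$. We obtain
\[
\Per(E_r)\geq\mathsf P+\mathsf P\Big(\lambda-\frac{1+X}T\Big)r-O(r^2).
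\]
Now integrate by means of \eqref{eq:coarea}, and compare the coefficients of $s^2$ with \eqref{eq:out}. The result is $\beta_0(\lambda+mT)\leq(1+X)/T$. By \eqref{eq:gap}, this means that $\beta_0\leq\beta$.

\smallskip
\textit{Step 5: the contradiction.} By \eqref{eq:gap}, $T>-\lambda/m$. So the right-hand side of \eqref{eq:in} is increasing in $\beta_0$, and Step 4 gives $v\leq\mathsf P\,\mathcal V(\alpha,\theta)$. Since $\zeta<\delta$, Lemma~\ref{l:narrow} and \eqref{eq:neg} yield
\[
v\leq\mathsf P\,\mathcal V(\alpha,\theta)<\frac{T\,\mathsf P}{J(v)}\,v\leq v ,
\]
which is absurd.
\end{proof}

\section{The Dilation Inequalities}\label{sec:dil}
Let $K\neq\R^n$ be a closed, symmetric, convex set with non-empty interior. Its \textit{inradius} is $w=\min_{\sn}h_K$. By symmetry, after a rotation,
\begin{equation}\label{eq:inradius}
wB_2^n\subset K\subset P_w .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:sphere}]
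Since $0<\sigma(K)<1$, we may assume \eqref{eq:inradius}, with $0<w<1$. Let $\|\cdot\|_K$ be the gauge of $K$, and define $u:\sn\to[0,\pi/2]$ by
\[
u(x)=\arcsin(w\|x\|_K)=\sup_{y\in wK^\circ}\arcsin\langle x,y\rangle .
\]
Here the polar set satisfies $wK^\circ\subset B_2^n$. For $|y|\leq1$, the number $\frac\pi2-\arcsin\langle x,y\rangle$ is the distance in $\mathbb S^n$ from $(x,0)$ to $(y,\sqrt{1-|y|^2})$. Hence $u$ is $1$-Lipschitz. For $\alpha\in(0,\pi/2)$, its sublevel sets are
\[
E^\alpha=\{u\leq\alpha\}=\Big(\frac{\sin\alpha}{w}K\Big)\cap\sn\subset Z_\alpha .
\]
Define the nondecreasing function $\theta(\alpha)\in[0,\alpha]$ by $\sigma(E^\alpha)=F(\theta(\alpha))$.

Since $|\nabla u|\leq1$, the coarea formula gives $\frac{d}{d\alpha}\sigma(E^\alpha)\geq\Per(E^\alpha)$ for almost every $\alpha$. By Theorem~\ref{t:band},
\[
\theta'(\alpha)\geq\frac{\tan\theta(\alpha)}{\tan\alpha}
\]
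for almost every $\alpha$ with $\theta(\alpha)>0$, and the inequality is strict if $\theta(\alpha)<\alpha$. The increment of the monotone function $\log\sin\theta(\alpha)$ is at least the integral of its derivative. Consequently,
\[
\alpha\longmapsto\frac{\sin\theta(\alpha)}{\sin\alpha}\qquad\text{is nondecreasing on }(0,\pi/2).
\]
Moreover, if this ratio is a positive constant on an interval, then the constant is $1$.

At $\sin\alpha=w$, we have $\sin\theta(\alpha)=b$. Let $0<t<1/w$, and take $\sin\alpha=tw$. Then $\sin\theta(\alpha)\geq tb$ if $t\geq1$, and $\sin\theta(\alpha)\leq tb$ if $t\leq1$. These are the asserted inequalities. For $t\geq1/w$, we simply have $\sigma(tK)=1$.

Finally, suppose that equality holds for some $t\neq1$ with $tb<1$. Then $tw<1$, and the ratio above equals $b/w$ on an interval. So $b=w$. The closed set $K\cap\sn$ then has full measure in the band $P_b\cap\sn$, and therefore coincides with it.
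\end{proof}

We record the form in which Theorem~\ref{t:sphere} will be used.

\begin{lemma}\label{l:cross}
Let $K$ be a closed, symmetric, convex set, let $b>0$, and set
\[
\Delta(r)=\sigma(r^{-1}K)-\sigma(r^{-1}P_b),\qquad r>0.
\]
If $\Delta(r_2)\geq0$, then $\Delta(r_1)\geq0$ for every $r_1<r_2$.
\end{lemma}

\begin{proof}
If $\sigma(r_2^{-1}K)=1$, then $r_2B_2^n\subset K$, and the claim is clear. Otherwise, there is $b'\in[b,r_2)$ with $\sigma(r_2^{-1}K)=\sigma(r_2^{-1}P_{b'})$. Apply Theorem~\ref{t:sphere} with $t=r_2/r_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:hull}]
Let $K$ be the closed convex hull of $A$. Then $\Delta(1)\geq0$, and so $\Delta\geq0$ on $(0,1)$ by Lemma~\ref{l:cross}. In polar coordinates,
\[
\vol_n(K)-\vol_n(P_b\cap B_2^n)=n\kappa_n\int_0^1\Delta(r)r^{n-1}dr\geq0 .
\]
If equality holds, then $\Delta=0$ almost everywhere on $(0,1)$. Since $\sigma(r^{-1}P_b)<1$ for $r>b$, the inradius of $K$ is at most $b$. So $A$ lies in a rotation of $P_b\cap\sn$, and it has the same measure. The converse is clear.
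\end{proof}

The passage from $\sigma$ to $\mathcal M_n$ is a standard monotone likelihood ratio argument.

\begin{proof}[Proof of Theorem~\ref{t:S}]
Let $R\in(0,\infty]$ be such that $\psi>0$ on $(0,R)$ and $\psi=0$ on $(R,\infty)$. Fix $t\geq1$. Since $V(e^s)$ is convex and nondecreasing, the function $L(r)=\psi(tr)/\psi(r)$ is nonincreasing on $(0,R)$, with values in $[0,1]$. For any closed, symmetric, convex set $K$ and any $b>0$, polar coordinates give
\begin{equation}\label{eq:polar}
\mu(tK)-\mu(tP_b)=n\kappa_n\,t^n\int_0^R\Delta(r)L(r)\psi(r)r^{n-1}dr .
\end{equation}

Suppose that $\mu(K)\geq\mu(P_b)$. Then $K$ contains a neighborhood of the origin, and so $r_0=\sup\{r:\Delta(r)\geq0\}$ is positive. By Lemma~\ref{l:cross}, $\Delta\geq0$ on $(0,r_0)$ and $\Delta<0$ on $(r_0,\infty)$. If $r_0\geq R$, then \eqref{eq:polar} is nonnegative. If $r_0<R$, then $\Delta L\geq\Delta L(r_0)$ on $(0,R)$, and \eqref{eq:polar} is at least $t^nL(r_0)(\mu(K)-\mu(P_b))\geq0$. We have shown that
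\begin{equation}\label{eq:imply}
\mu(K)\geq\mu(P_b)\quad\Longrightarrow\quad\mu(tK)\geq\mu(tP_b)\quad\text{for all }t\geq1 .
\end{equation}

Now let $\mu(K)=\mu(P_b)<1$ and $t<1$. If we had $\mu(tK)>\mu(tP_b)$, then $\mu(tK)\geq\mu(tP_{b'})$ for some $b'>b$. By \eqref{eq:imply}, $\mu(K)\geq\mu(P_{b'})>\mu(P_b)$, a contradiction.

For the equality case, we may assume that $t>1$, by replacing $(K,b,t)$ with $(tK,tb,1/t)$ if necessary. Here $R=\infty$, and $L$ is positive and strictly decreasing. So equality in the argument above forces $\Delta=0$ almost everywhere. As before, $K$ then lies in a rotation of $P_b$. The two closed sets have the same measure, and so they coincide.
\end{proof}

\begin{example}\label{ex:fail}
Choose $R>4$ such that $\vol_n(P_1\cap RB_2^n)>\vol_n(4B_2^n)$. Let $\mu$ have density proportional to $\mathbf 1_{B_2^n}+\epsilon\mathbf 1_{RB_2^n}$, and let $K=2B_2^n$. For small $\epsilon>0$,
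\[
\mu(P_{1/2})<\mu(K)<\mu(2K)<\mu(P_1).
\]
Hence $\mu(K)=\mu(P_b)$ for some $b\in(1/2,1)$, and yet $\mu(2K)<\mu(2P_b)$. So the S-inequality can fail for a rotationally invariant, radially nonincreasing density.
\end{example}

\section{The Small Mass Regime}\label{sec:small}
In this section, $p\leq0$, $\mu\in\mathcal M_n^+$ and $\Phi=\Phi_\mu$. The function $\Phi'$ is positive, continuous and nonincreasing on $[0,\infty)$. Since $\Phi$ is strictly increasing, \eqref{eq:inradius} shows that every closed, symmetric, convex set $K$ satisfies
\begin{equation}\label{eq:ball}
\mu(K)\geq\Phi(b)\quad\Longrightarrow\quad bB_2^n\subset K .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:iso}]
Differentiating the inequality $\mu(tK)\geq\Phi(tb)$ at $t=1$ and using \eqref{eq:S0}, we get $S_0^\mu(K)\geq b\,\Phi'(b)$. By \eqref{eq:ball}, $h_K\geq b$. Therefore
\[
S_p^\mu(K)=\int_{\sn}h_K^{-p}\,dS^\mu_{K,0}\geq b^{1-p}\Phi'(b).
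\]
For large $R$, choose $b_R>b$ such that $K_R=P_{b_R}\cap RB_2^n$ has measure $\Phi(b)$. Then $b_R\to b$ as $R\to\infty$, and
\[
S^\mu_p(K_R)\leq b_R^{1-p}\Phi'(b_R)+n\kappa_nR^{n-p}\psi(R).
\]
Under Property \textbf{(D)}$_p$, the right-hand side tends to $b^{1-p}\Phi'(b)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mink}(1)]
Fix $b$ with $\nu(\sn)<b^{1-p}\Phi'(b)$. Let $\varphi(s)=s^p/p$ if $p<0$, and $\varphi(s)=\log s$ if $p=0$. This is an increasing function, which we extend to $s=\infty$ by its limit. We maximize
\[
\mathcal G(K)=\mu(K)-\int_{\sn}\varphi(h_K)\,d\nu
\]
over all closed, symmetric, convex sets $K$, possibly unbounded, with $\mu(K)\geq\Phi(b)$.

By \eqref{eq:ball}, all of these sets have $h_K\geq b$, and so the supremum is finite. Take a maximizing sequence $K_j$. The gauges $\|\cdot\|_{K_j}$ are $(1/b)$-Lipschitz seminorms. Along a subsequence, they converge locally uniformly to the gauge of a closed, symmetric, convex set $K$. Then $\mu(K_j)\to\mu(K)$ and $\liminf h_{K_j}\geq h_K$ pointwise. By Fatou's lemma, $K$ is a maximizer.

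We claim that $\mu(K)>\Phi(b)$. Suppose not. For $t>1$, the difference $\varphi(ts)-\varphi(s)$ is nonincreasing in $s$. Theorem~\ref{t:S} therefore gives
\[
\mathcal G(tK)-\mathcal G(K)\geq\Phi(tb)-\Phi(b)-\big(\varphi(tb)-\varphi(b)\big)\nu(\sn).
\]
The right-hand side vanishes at $t=1$, where its derivative is $b\,\Phi'(b)-b^p\nu(\sn)>0$. This contradicts maximality.

Next, we claim that $K$ is bounded. Otherwise, $K$ contains a line $\R e$. Then $h_K=\infty$ on $\sn\setminus e^\perp$, and this set has positive $\nu$-measure. If $p=0$, it follows that $\mathcal G(K)=-\infty$, which is impossible. If $p<0$, the set $K\cap RB_2^n$ is admissible for large $R$, by the previous claim. Its support function is at most $\min\{h_K,R\}$, so
\[
\mathcal G(K\cap RB_2^n)-\mathcal G(K)\geq\frac{R^p}{|p|}\,\nu(\sn\setminus e^\perp)-\mu(\R^n\setminus RB_2^n).
\]
By Property \textbf{(D)}$_p$, the last term is $o(R^p)$. So the right-hand side is positive for large $R$, again a contradiction.

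Thus $K\in\kne$. Let $g\in C(\sn)$ be even. For small $|s|$, the body $[h_K+sg]$ is admissible, and its support function is at most $h_K+sg$. Hence the function
\[
s\longmapsto\mu([h_K+sg])-\int_{\sn}\varphi(h_K+sg)\,d\nu
\]
has a local maximum at $s=0$. By \eqref{eq:var}, $\int g\,dS^\mu_{K,1}=\int g\,h_K^{p-1}d\nu$. Both measures are even, and so $\nu=h_K^{1-p}S^\mu_{K,1}=S^\mu_{K,p}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:mink}(2)]
By Property \textbf{(D)}$_p$, we have $\psi(r)\leq Cr^{p-n}$ for all $r>0$. The formula for $\Phi'$ then gives $\Phi'(b)\leq C'b^{p-1}$, so $\mathfrak m_p(\mu)<\infty$.

Let $\mathfrak m_p(\mu)<M'<M$, and let $C_\epsilon=\{u\in\sn:|u-e_n|\leq\epsilon\}$. We will find $\epsilon>0$ such that
\begin{equation}\label{eq:caps}
S^\mu_{K,p}(C_\epsilon\cup-C_\epsilon)<M'\qquad\text{for every }K\in\kne .
\end{equation}
Any even measure of mass $M$, with smooth positive density, that gives these two caps mass at least $M'$ is then as required.

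Fix $R>0$, and let $\rho_K$ be the radial function of $K$. Since $\langle y,n_K(y)\rangle\leq|y|$, the part of $\partial K$ outside $RB_2^n$ contributes to $S^\mu_p(K)$ at most
\begin{equation}\label{eq:far}
\int_{\{\rho_K>R\}}\rho_K^{\,n-p}\,\psi(\rho_K)\,d\mathcal H^{n-1}\leq n\kappa_n\sup_{r>R}r^{n-p}\psi(r).
\end{equation}

Now let $\Gamma_K$ be the set of points of $\partial K\cap RB_2^n$ that have an outer normal in $C_\epsilon$. Suppose that it is non-empty. Fix one such point, with normal $u_0\in C_\epsilon$, and put $b=h_K(u_0)\in(0,R]$. If $y\in\Gamma_K$ has normal $u\in C_\epsilon$, then $|h_K(u)-b|\leq2R\epsilon$ and $y_n\geq b-3R\epsilon$. For $\epsilon<1$, the orthogonal projection of $\Gamma_K$ to $e_n^\perp$ is injective, with Jacobian at least $1-\epsilon$. Since $\psi$ is nonincreasing, the sets $\pm\Gamma_K$ together contribute at most
\begin{equation}\label{eq:near}
\frac{(b+2R\epsilon)^{1-p}}{1-\epsilon}\,\Phi'\big((b-3R\epsilon)_+\big).
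\end{equation}
For fixed $R$, this converges to $b^{1-p}\Phi'(b)\leq\mathfrak m_p(\mu)$ as $\epsilon\to0$, uniformly in $b\in[0,R]$. We first choose $R$ so that \eqref{eq:far} is small, and then choose $\epsilon$ using \eqref{eq:near}. This gives \eqref{eq:caps}.
\end{proof}

\end{document}
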